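\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\newcommand{\R}{{\mathbb R}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spt}{spt}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Lipschitz estimates for subquadratic costs]{Lipschitz estimates in optimal transport for subquadratic costs and $C^{p'}$-regularity in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $2<q\le 4$ we show that $q$-harmonic functions in $\R^3$ are $C^{1,\sigma}$ with $\sigma>1/(q-1)$. This proves the $C^{p'}$-regularity conjecture in dimension three for these exponents. For the cost $|x-y|^p$ in $\R^3$, $4/3\le p<2$, we deduce $\e$-regularity at fixed points and partial regularity of optimal maps.
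\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The starting point of this paper is the work of Guti\'errez and Montanari \cite{GM}, whose $L^\infty$-estimates were meant as a first step in extending the regularity theory of Goldman and Otto \cite{GO} to the costs $|x-y|^p$. These costs degenerate on the diagonal, so the results for general costs in \cite{DF,OPR} do not apply. Koch \cite{K} later showed that near the identity the problem linearizes to the $q$-Laplace equation, $q=p/(p-1)$. Goldman and Koch \cite{GK} proved partial regularity away from the fixed points of the map, and left the fixed points as an open problem. See also \cite{CGN} for perturbative results and \cite{GKT} for large-scale regularity.

The main obstacle lies in the linearized equation. The displacement $Tx-x$ is modelled on $|\nabla u|^{q-2}\nabla u$ with $u$ $q$-harmonic, and to iterate one needs this field to vanish faster than linearly at its zeros. That is, one needs $u\in C^{1,\sigma}$ with $\sigma>1/(q-1)$. For $p>2$ the faster vanishing fails already in the plane \cite{IM}. For $p<2$ the required estimate is equivalent, by \cite{ATU2,MWZ2}, to the \emph{$C^{p'}$-regularity conjecture}: functions with bounded $q$-Laplacian, $q>2$, are locally $C^{1,1/(q-1)}$. Ara\'ujo, Teixeira and Urbano \cite{ATU1} proved the conjecture in the plane, using the quasiregular estimates of \cite{BK}. For $n\ge3$ it is known when $q$ is sufficiently close to $2$ \cite{LL,Oh2}, when $q$ is sufficiently large \cite{MWZ1}, and for special classes such as axially symmetric solutions \cite{ATU2,Oh1}. The two thresholds are not explicit, and to our knowledge the conjecture had not been established for any specified pair $(n,q)$ with $n\ge3$.

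We prove the conjecture for $n=3$ and all $2<q\le4$; see Theorem \ref{thm:grad} and Corollary \ref{cor:conj}. With this we solve the problem of Goldman and Koch in $\R^3$ for $4/3\le p<2$. An optimal map that is close to the identity is bi-Lipschitz (Theorem \ref{thm:eps}), and every optimal map between H\"older densities is locally bi-Lipschitz on an open set of full measure (Theorem \ref{thm:partial}). We do not settle the remaining exponents and dimensions. The transport results, however, hold for every $(n,q)$ for which the conjecture does; see Remark \ref{rmk:other}.

The proof of Theorem \ref{thm:grad} is not perturbative. It rests on a weighted $L^2$-inequality for vector fields obtained by separation of variables, a technique that goes back to Cordes \cite{C}; see also \cite{CM}. We apply it to $W=|\nabla u|^{(q-2)/2}\nabla u$. The pointwise information that the equation gives on $DW$ does not suffice for this. The new point is that the Pohozaev identity is also \emph{quadratic} in $W$, so it can be added with a Lagrange multiplier. One multiplier then makes all the spherical modes coercive at once.

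Section \ref{sec:grad} is devoted to $q$-harmonic functions and can be read on its own. The $\e$-regularity theorem is proved in Section \ref{sec:lip}, and partial regularity in Section \ref{sec:partial}. The appendix contains the elementary verification that a certain determinant is positive.

\section{Gradient estimates for $q$-harmonic functions}\label{sec:grad}

Let $q>2$. A function $u\in W^{1,q}$ is $q$-harmonic if $\Delta_qu=\dv(|\nabla u|^{q-2}\nabla u)=0$ weakly. We use the following classical facts \cite{U,D,BI}. There is $\alpha_0=\alpha_0(n,q)>0$ such that
\begin{equation}\label{eq:classical}
\sup_{B_{r/2}}|\nabla u|+r^{\alpha_0}[\nabla u]_{C^{0,\alpha_0}(B_{r/2})}\le C\Big(\fint_{B_r}|\nabla u|^q\Big)^{1/q}.
\end{equation}
Moreover, $u$ is smooth where $\nabla u\neq0$, and
\[
W=|\nabla u|^{(q-2)/2}\nabla u\in W^{1,2}_{\rm loc}.
\]

\begin{theorem}\label{thm:grad}
Let $n=3$ and $2<q\le4$. There are $\sigma\in(\frac1{q-1},1)$ and $C$, depending only on $q$, such that every $q$-harmonic function in $B_1$ satisfies
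\begin{equation}\label{eq:main}
[\nabla u]_{C^{0,\sigma}(B_{1/2})}\le C\,\|\nabla u\|_{L^q(B_1)}.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:conj}
Let $2<q\le4$ and let $\Omega\subset\R^3$ be open. If $u\in W^{1,q}_{\rm loc}(\Omega)$ and $\Delta_qu\in L^\infty_{\rm loc}(\Omega)$, then $u\in C^{1,1/(q-1)}_{\rm loc}(\Omega)$.
\end{corollary}

The exponent is optimal, as $|x|^{q/(q-1)}$ shows. To obtain the corollary, note that Caccioppoli's inequality and a covering allow us to replace the norm in \eqref{eq:main} by $\|u\|_{L^\infty(B_1)}$. Such an estimate, with any $\sigma>1/(q-1)$, implies the stated regularity by \cite[Theorem 2]{ATU2}; see \cite[Proposition 3.2]{MWZ2} for this formulation.

In the rest of this section $n=3$, and we set
\[
k=q-1\in(1,3],\qquad c_1=\frac{2k(k+2)}{(k-1)^2},\qquad c_2=\frac{4(k+1)}{(k-1)^2}.
\]
For a vector field $Z$ we write
\begin{align*}
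Q(DZ)&=\tr\big((DZ)^2\big)-(\dv Z)^2,\\
N(DZ)&=c_1(\dv Z)^2+c_2|\curl Z|^2-Q(DZ).
\end{align*}
Both are quadratic forms in $DZ$.

\subsection{Two quadratic relations}

\begin{lemma}\label{lem:two}
If $u$ is $q$-harmonic in $B_1\subset\R^3$, then
\begin{equation}\label{eq:pointwise}
N(DW)\le0\quad\text{a.e.},
\end{equation}
and for every Lipschitz field $\Phi$ with compact support in $B_1$,
\begin{equation}\label{eq:poho}
\int\Big(W\otimes W-\frac1q|W|^2I\Big):D\Phi\,dx=0.
\end{equation}
\end{lemma}

\begin{proof}
We have $DW=0$ a.e. on $\{W=0\}$. At any other point, choose coordinates with $\nabla u=|\nabla u|e_3$. Then, with $M$ a symmetric $2\times2$ matrix,
\[
D^2u=\begin{pmatrix}M&\xi\\ \xi^T&t\end{pmatrix},\qquad
DW=|\nabla u|^{(q-2)/2}\begin{pmatrix}M&\xi\\ \frac q2\xi^T&\frac q2t\end{pmatrix}.
\]
The equation reads $\tr M=-kt$, so $|M|^2\ge k^2t^2/2$. By homogeneity we may assume that $|\nabla u|=1$ at the point. Then
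\[
\dv W=-\tfrac{k-1}2\,t,\qquad|\curl W|=\tfrac{k-1}2\,|\xi|,\qquad Q(DW)=|M|^2+(k+1)|\xi|^2+kt^2,
\]
and \eqref{eq:pointwise} follows. Identity \eqref{eq:poho} says that the derivative at $\e=0$ of $\int|\nabla(u\circ(I+\e\Phi)^{-1})|^q$ vanishes, which holds because $u$ minimizes the $q$-energy.
\end{proof}

\subsection{A weighted inequality}

For $0<\gamma\le1$ we put
\begin{equation}\label{eq:param}
\theta=\frac{k+1}{2k}\,\gamma,\qquad s=1+2\theta,\qquad\lambda=1+\frac\gamma k,\qquad\mu=\frac{3k+4}{k-1}\,\gamma.
\end{equation}
If $u$ were homogeneous of degree $\lambda$, then $W$ would have degree $\theta$ and $|\nabla u|^{q-2}\nabla u$ would have degree $\gamma$. These are the rates of vanishing that we have to exclude. Notice that $\lambda=1+2\theta/q$ and $3+2\theta-\lambda=2+\gamma$. With $r=|x|$ and $\omega=x/r$, let
\[
dm=r^{-3-2\theta}dx,\qquad P(Z)=(3+2\theta)(Z\cdot\omega)^2-\lambda|Z|^2.
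\]

\begin{lemma}\label{lem:weighted}
For $1<k\le3$ and $0<\gamma\le1$ there is $c=c(k,\gamma)>0$ such that
\begin{equation}\label{eq:weighted}
\int\big(r^2N(DZ)+\mu P(Z)\big)\,dm\ge c\int\big(r^2|DZ|^2+|Z|^2\big)\,dm
\end{equation}
for all $Z\in W^{1,2}(\R^3;\R^3)$ with compact support in $\R^3\setminus\{0\}$.
\end{lemma}

\begin{proof}
We may assume that $Z$ is smooth. We integrate the identity
\[
Q(DZ)=\partial_i\partial_j(Z_iZ_j)-2\dv(Z\dv Z)
\]
against $r^{-s}$ to get
\begin{equation}\label{eq:null}
\int r^2Q(DZ)\,dm=s\int\Big((3+2\theta)(Z\cdot\omega)^2-|Z|^2-2r(Z\cdot\omega)\dv Z\Big)\,dm.
\end{equation}

Let $Y$ run through a real orthonormal basis of spherical harmonics, with $-\Delta_{S^2}Y=\Lambda Y$ and $\Lambda\in\{0,2,6,12,\dots\}$. For $\Lambda>0$ let $\Psi=\Lambda^{-1/2}\nabla_{S^2}Y$. The fields $Y\omega$, $\Psi$, $\omega\times\Psi$ form an orthonormal basis of $L^2(S^2;\R^3)$. So we can write
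\[
Z=r^\theta\sum_Y\big(f\,Y\omega+g\,\Psi+w\,\omega\times\Psi\big),
\]
where $f,g,w$ are compactly supported functions of $\log r$, and $g=w=0$ when $\Lambda=0$. We have
\begin{align*}
r^{1-\theta}\dv Z&=\sum_Y\big(f'+(\theta+2)f-\sqrt\Lambda\,g\big)Y,\\
r^{1-\theta}\curl Z&=\sum_Y\Big[\big(g'+(\theta+1)g-\sqrt\Lambda\,f\big)\,\omega\times\Psi-\sqrt\Lambda\,w\,Y\omega-\big(w'+(\theta+1)w\big)\Psi\Big].
\end{align*}
Take the Fourier transform in $\log r$, with dual variable $\tau$, and keep the letters $f,g,w$ for the transforms. By \eqref{eq:null} and Plancherel's theorem, the left hand side of \eqref{eq:weighted} is the sum over $Y$ of the integrals in $\tau$ of
\begin{align*}
&c_1\big|(\theta+2+i\tau)f-\sqrt\Lambda\,g\big|^2+c_2\big|(\theta+1+i\tau)g-\sqrt\Lambda\,f\big|^2+c_2\big(\Lambda+(\theta+1)^2+\tau^2\big)|w|^2\\
&\quad+s\big(2|f|^2-2\sqrt\Lambda\,\mathrm{Re}(f\bar g)+|g|^2+|w|^2\big)+\mu\big((2+\gamma)|f|^2-\lambda|g|^2-\lambda|w|^2\big).
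\end{align*}
Set
\begin{equation}\label{eq:ABX}
\begin{gathered}
A=c_1(\theta+2)^2+2s+\mu(2+\gamma),\qquad B=c_2(\theta+1)^2+s-\mu\lambda,\\
X=c_1(\theta+2)+c_2(\theta+1)+s,\qquad\Delta(\Lambda)=(A+c_2\Lambda)(B+c_1\Lambda)-\Lambda X^2.
\end{gathered}
\end{equation}
The integrand then equals
\begin{align*}
&(A+c_2\Lambda+c_1\tau^2)|f|^2+(B+c_1\Lambda+c_2\tau^2)|g|^2-2\sqrt\Lambda\,\mathrm{Re}\big((X+i(c_1-c_2)\tau)f\bar g\big)\\
&\quad+(B+c_2\Lambda+c_2\tau^2)|w|^2.
\end{align*}
The Hermitian form in $(f,g)$ has determinant
\[
\Delta(\Lambda)+\big(c_2A+c_1(B+2c_2\Lambda)\big)\tau^2+c_1c_2\tau^4.
\]

Clearly $A>0$, which takes care of $\Lambda=0$. By Lemma \ref{lem:det} in the appendix, $B+2c_2>0$ and $\Delta(\Lambda)>0$ for $\Lambda=2,6,12,\dots$. Since $\Delta$ is quadratic with leading coefficient $c_1c_2$, the determinant is at least $c(1+\Lambda+\tau^2)^2$. The first diagonal entry is positive and the trace is at most $C(1+\Lambda+\tau^2)$. Hence the integrand is at least
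\[
c\,(1+\Lambda+\tau^2)\big(|f|^2+|g|^2+|w|^2\big).
\]
This controls the right hand side of \eqref{eq:weighted}, by the formulas above and the identity $|DZ|^2=Q(DZ)+(\dv Z)^2+|\curl Z|^2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:grad}}

By \eqref{eq:classical}, translation and scaling, it is enough to prove that
\begin{equation}\label{eq:goal}
|\nabla u(x)-\nabla u(0)|\le C|x|^\sigma\ \text{ in }B_1\qquad\text{whenever }\sup_{B_1}|\nabla u|\le1.
\end{equation}
We assume this normalization from now on.

\emph{Step 1: a gain of integrability.} Fix $\theta\in(0,q/2k]$, that is, $\gamma\in(0,1]$. Let $\zeta$ be Lipschitz with compact support in $B_1\setminus\{0\}$, and let $Z=\zeta W$. Since $\zeta DW=DZ-W\otimes\nabla\zeta$, inequality \eqref{eq:pointwise} gives
\[
N(DZ)\le C\big(|DZ||W||\nabla\zeta|+|W|^2|\nabla\zeta|^2\big).
\]
Next, $D(r^{-3-2\theta}x)=r^{-3-2\theta}\big(I-(3+2\theta)\,\omega\otimes\omega\big)$ and $\lambda=1+2\theta/q$. So \eqref{eq:poho} with $\Phi=\zeta^2r^{-3-2\theta}x$ gives
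\[
\Big|\int P(Z)\,dm\Big|\le C\int r|\nabla\zeta||W||Z|\,dm.
\]
Inserting both bounds in \eqref{eq:weighted} and using Young's inequality, we obtain
\begin{equation}\label{eq:hardy}
\int\zeta^2|W|^2\,dm\le C_\theta\int r^2|\nabla\zeta|^2|W|^2\,dm.
\end{equation}

Let $J(t)=\int_{B_{1/2}}|W|^2r^{-3-2t}dx$, and define $\e_\theta>0$ by $4C_\theta\e_\theta^2=1$. We claim that
\begin{equation}\label{eq:gain}
J(\theta-\e_\theta)<\infty\quad\Longrightarrow\quad J(\theta+\e_\theta)\le C(q,\theta).
\end{equation}
Take $\chi\in C_c^\infty(B_1)$ equal to $1$ on $B_{1/2}$, and let $\zeta=\chi\min\{r^{-\e_\theta},jr^{\e_\theta}\}$. This function is admissible in \eqref{eq:hardy}. Indeed, cutting it off in $B_{2\rho}\setminus B_\rho$ produces an error at most $Cj^2\int_{B_{2\rho}}|W|^2r^{2\e_\theta}dm$, which tends to $0$ with $\rho$. We have $r^2|\nabla\zeta|^2\le2\e_\theta^2\zeta^2+C|\nabla\chi|^2$. Absorbing the first term and letting $j\to\infty$ proves \eqref{eq:gain}.

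\emph{Step 2: critical points.} Suppose that $\nabla u(0)=0$. By \eqref{eq:classical}, the number $\theta^*=\sup\{t:J(t)<\infty\}$ is positive. If $\theta^*\le q/2k$, then \eqref{eq:gain} with $\theta=\theta^*$ contradicts the definition of $\theta^*$. Hence $\theta^*>q/2k$, and we may apply \eqref{eq:gain} with $\theta=q/2k$. The constants now depend only on $q$. Since $|W|^2=|\nabla u|^q$, estimate \eqref{eq:classical} yields
\begin{equation}\label{eq:critical}
\sup_{B_r}|\nabla u|\le C_0r^{\sigma_0}\quad(0<r\le1),\qquad\text{with }\sigma_0=\sigma_0(q)>1/k.
\end{equation}

\emph{Step 3: general points.} Fix $1/k<\sigma<\min\{\sigma_0,1\}$, and $\varrho\in(0,1/2)$ with $C_0\varrho^{\sigma_0}\le\varrho^\sigma/2$. By \eqref{eq:classical}, the gradients of normalized solutions are compact under locally uniform convergence. So \eqref{eq:critical} provides $\delta>0$ such that $|\nabla u(0)|\le\delta$ implies $\sup_{B_\varrho}|\nabla u|\le\varrho^\sigma$. We apply this to $\varrho^{-j(1+\sigma)}u(\varrho^jx)$, for $j=0,1,\dots$, as long as $|\nabla u(0)|\le\delta\varrho^{j\sigma}$. The result is
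\[
\sup_{B_r}|\nabla u|\le C\big(r^\sigma+|\nabla u(0)|\big)\qquad(0<r\le1).
\]
This gives \eqref{eq:goal} for $|x|\ge r_0:=|\nabla u(0)|^{1/\sigma}$.

If $r_0>0$, the function $\tilde u(x)=r_0^{-1-\sigma}u(r_0x)$ satisfies $|\nabla\tilde u|\le C$ in $B_1$ and $|\nabla\tilde u(0)|=1$. By \eqref{eq:classical}, $|\nabla\tilde u|\ge1/2$ in a ball of fixed radius about the origin, and there Schauder estimates bound $D^2\tilde u$. Therefore $|\nabla\tilde u(x)-\nabla\tilde u(0)|\le C|x|\le C|x|^\sigma$ in $B_1$, which is \eqref{eq:goal} for $|x|<r_0$. \qed

\begin{remark}\rm
Step 3 also gives $|D^2u|\le C|\nabla u|^{1-1/\sigma}$ locally, at the points where $\nabla u\neq0$. Since $\sigma(q-1)>1$, the field $|\nabla u|^{q-2}\nabla u$ is of class $C^1$, and its derivative vanishes on the critical set.
\end{remark}

\section{Lipschitz estimates for optimal maps}\label{sec:lip}

Let $1<p<2$, $q=p/(p-1)$, $h(z)=|z|^p/p$ and $c(x,y)=h(y-x)$. Let $\rho_0,\rho_1$ be compactly supported densities in $\R^n$ with the same mass. By \cite{GMc}, the optimal plan is unique and is given by a map $T$, and the optimal map $T^*$ from $\rho_1$ to $\rho_0$ is its inverse almost everywhere. Let $S$ be the support of the plan. There are Lipschitz potentials $\phi,\psi$ with
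\begin{equation}\label{eq:dual}
\psi(y)-\phi(x)\le c(x,y)\ \text{ on }\spt\rho_0\times\spt\rho_1,\qquad\text{with equality on }S.
\end{equation}
In particular,
\begin{equation}\label{eq:mono}
c(x,y)+c(x',y')\le c(x,y')+c(x',y)\qquad\text{for }(x,y),(x',y')\in S.
\end{equation}

\begin{theorem}\label{thm:eps}
Let $n=3$ and $4/3\le p<2$. More generally, let $n\ge 2$ and $1<p<2$ be such that \eqref{eq:main} holds in $\R^n$ with some $\sigma>1/(q-1)$. For every $0<\beta<1$ and $L>0$ there is $\e>0$ such that, if
\begin{equation}\label{eq:small}
\int_{B_4}|Tx-x|^p\,dx+\|\rho_0-1\|_{C^{0,\beta}(B_4)}+\|\rho_1-1\|_{C^{0,\beta}(B_4)}\le\e,
\end{equation}
then $T$ has a representative satisfying
\[
|(Tx-x)-(Tx'-x')|\le L\,|x-x'|\qquad\text{for all }x,x'\in B_1.
\]
In particular, $T$ is bi-Lipschitz in $B_1$ if $L<1$.
\end{theorem}

Around each point we pass through three ranges of scales. In the first, the displacement is modelled on the $q$-Laplace equation; only here is \eqref{eq:main} needed. In the second, the displacement is nearly a nonzero constant, and it is modelled on a linear equation. In the third, the scale is much smaller than the displacement, and the cost is nearly quadratic.

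The alternative between degenerate and nondegenerate scales is familiar from \cite{D,DM}, and the third range follows the scheme of \cite{GO,OPR}. Lemma \ref{lem:Linf} is a variant of the estimates in \cite{BJR,GM,K,GK}, and Lemma \ref{lem:lin} is a variant of the linearization in \cite{K}; compare also \cite{GKT}. We prove the versions that we need.

\subsection{$L^\infty$-estimates}

\begin{lemma}\label{lem:Linf}
Let $0<r<R$. Suppose that for every $z\in B_R$ there is $(x',y')\in S$ with $|x'-z|\le r/2$ and $|y'-z|\le r/2$. Then $|y-x|\le C_p\,r$ for all $(x,y)\in S$ such that $x$ or $y$ lies in $B_{R-r}$.
\end{lemma}

\begin{proof}
Assume $d=|y-x|>r$. Let $z\in[x,y]$ be at distance $r$ from an endpoint lying in $B_{R-r}$. By \eqref{eq:mono}, $d^p\le(3r/2)^p+(d-r/2)^p$. Hence $\frac p2\,r\,(d/2)^{p-1}\le(3r/2)^p$.
\end{proof}

Under \eqref{eq:small}, Chebyshev's inequality shows that the lemma applies with $R=3$ and $r=C\e^{1/(n+p)}$.

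\subsection{Linearization}

We shall make invertible affine changes of $x$ and of $y$, multiply the plan or the cost by positive constants, and add to the cost $C^1$ functions of one variable. These operations preserve \eqref{eq:dual} and \eqref{eq:mono}. We call the outcome a \emph{problem}, and keep for it the letters $c,\rho_i,T,S,\phi,\psi$. Costs that differ by a positive factor and by functions of one variable are identified.

For $a\in\overline B_1$ and $t=1-|a|$ define
\[
H_a(z)=\frac{h(a+tz)-h(a)-t\nabla h(a)\cdot z}{t^2}\ \text{ if }t>0,\qquad H_a(z)=\frac12D^2h(a)z\cdot z\ \text{ if }t=0.
\]
These functions are strictly convex, they depend continuously on $a$ in $C^1_{\rm loc}$, and $H_0=h$. The standard inequalities for $h$ give, with constants depending only on $p$,
\begin{equation}\label{eq:H}
H_a(z)\approx(|a|+t|z|)^{p-2}|z|^2,\qquad|\nabla H_a(z)|\le C(|a|+t|z|)^{p-2}|z|.
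\end{equation}
We also use $H_*(z)=|z|^2/2$, which satisfies \eqref{eq:H} with $|a|=1$ and $t=0$.

\begin{definition}\rm
Let $H$ be one of these functions and let $0<\delta,\eta<1$. A problem is \emph{$(H,\delta,\eta)$-flat} if
\begin{enumerate}
\item[(F1)] $c(x,y)=\delta^2H\big((y-x)/\delta\big)+e(x,y)$, with $|\nabla e|\le\eta\delta$ in $B_2\times B_2$;
\item[(F2)] $|\rho_0-1|\le\eta\delta$ and $|\rho_1-1|\le\eta\delta$ in $B_1$;
\item[(F3)] $|y-x|\le1/2$ whenever $(x,y)\in S$ and $x$ or $y$ lies in $B_1$;
\item[(F4)] $\fint_{B_1}H\big((Tx-x)/\delta\big)\,dx\le1$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:lin}
Consider a sequence of $(H_j,\delta_j,\eta_j)$-flat problems with $\delta_j,\eta_j\to0$. Assume that $H_j=h$ for all $j$, or $H_j=H_*$ for all $j$, or $H_j=H_{a_j}$ with $a_j\to a\in\partial B_1$. Let $H=\lim H_j$ and $v_j=(T_j-I)/\delta_j$. Then:
\begin{enumerate}
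\item[(a)] $\sup\{|y-x|:(x,y)\in S_j,\ x\in B_{3/4}\text{ or }y\in B_{3/4}\}\to0$.
\item[(b)] Along a subsequence, $v_j\to v$ in measure in $B_{1/2}$ and $H_j(v_j)\to H(v)$ in $L^1(B_{1/2})$. Here $\int_{B_{2/3}}H(v)\le|B_1|$ and, for some function $\phi$,
\[
\dv v=0,\qquad\nabla H(v)=\nabla\phi\qquad\text{in }B_{2/3}.
\]
\end{enumerate}
\end{lemma}

If $H=h$, then $\phi$ is $q$-harmonic and $v=|\nabla\phi|^{q-2}\nabla\phi$. Otherwise $\phi$ solves a uniformly elliptic equation with constant coefficients, and $\|v\|_{C^2(B_{1/2})}\le C(n,p)$.

\begin{proof}
By \eqref{eq:H} and (F4), $v_j$ is bounded in $L^p(B_1)$.

(a) Suppose that along a subsequence there are such pairs with $z=y-x$ satisfying $d_0\le|z|\le1/2$, where $d_0>0$. Fix $0<\tau<1/4$, and take the point of $[x,y]$ at distance $\tau|z|$ from an endpoint lying in $B_{3/4}$. Since $T_j-I\to0$ in $L^1(B_1)$, there is $(x',y')\in S_j$ with both entries within $o(1)$ of that point. With $g=\delta_j^2H_j(\cdot/\delta_j)\ge0$, inequality \eqref{eq:mono} gives
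\[
g(z)\le g\big(\tau z+o(1)\big)+g\big((1-\tau)z+o(1)\big)+o(\delta_j).
\]
By \eqref{eq:H} we have $g(z)\ge c(d_0)\delta_j$, $|\nabla g|\le C(d_0)g(z)$ in $B_1$, and $g(\tau z)\le C\tau^pg(z)$. By convexity, $g((1-\tau)z)\le(1-\tau)g(z)$. Thus $1\le C\tau^p+1-\tau$, which is false for small $\tau$.

(b) Subtracting $e_j(x,x)$ from the cost, we may assume $|e_j(x,y)|\le C\eta_j\delta_j|y-x|$. Divide the cost and the potentials by $\delta_j$, and normalize $\int_{B_1}\phi_j=0$. From \eqref{eq:dual} we get, a.e. in $B_1$,
\begin{equation}\label{eq:pot}
\nabla\phi_j=\nabla H_j(v_j)+O(\eta_j),\qquad\frac{\psi_j\circ T_j-\phi_j}{\delta_j}=H_j(v_j)+O(\eta_j)|v_j|.
\end{equation}

We first claim that, along a subsequence, $v_j\rightharpoonup v$ in $L^p(B_1)$, $\phi_j\rightharpoonup\phi$ in $W^{1,2}(B_1)$, and
\begin{equation}\label{eq:product}
\phi_jv_j\rightharpoonup\phi v\quad\text{in }L^1(B_1).
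\end{equation}
If $H_j=h$, then $\phi_j$ is bounded in $W^{1,q}$ and the claim follows from Rellich's theorem. In the other cases $t_j\to0$, where $t_j$ is the parameter in \eqref{eq:H}. Split $v_j=v_j'+v_j''$, with $v_j'=v_j\mathbf 1_{\{t_j|v_j|\le1\}}$, and let $m_j=t_j^{(2-p)/p}$. By \eqref{eq:H}, (F4) and \eqref{eq:pot},
\[
\|v_j'\|_{L^2}+\|\phi_j\|_{W^{1,2}}+\|m_j\phi_j\|_{W^{1,q}}\le C,\qquad\|v_j''\|_{L^p}\le Cm_j.
\]
By Rellich's theorem $\phi_j\to\phi$ in $L^2$ and $m_j\phi_j\to0$ in $L^q$. Hence $\phi_jv_j''\to0$ in $L^1$, while $v_j'\rightharpoonup v$ in $L^2$. This proves the claim. In all cases $v$ and $\nabla\phi$ lie in dual Lebesgue spaces.

Let $0\le\zeta\in C_c^\infty(B_{2/3})$. By (a), for large $j$ the function $\zeta\circ T_j$ vanishes outside $B_{3/4}$. In $B_{3/4}$ we have $\zeta\circ T_j-\zeta=\delta_j\,v_j\cdot G_j$, where $G_j\to\nabla\zeta$ uniformly. We omit the index $j$ on the densities. Since $T_j$ pushes $\rho_0$ to $\rho_1$,
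\[
\int v_j\cdot G_j\,\rho_0=\int\zeta\,\frac{\rho_1-\rho_0}{\delta_j}\to0,
\]
and so $\dv v=0$. For the same reason,
\begin{equation}\label{eq:energy}
\int(\zeta\circ T_j)\,\frac{\psi_j\circ T_j-\phi_j}{\delta_j}\,\rho_0+\int\zeta\,\frac{\phi_j-\psi_j}{\delta_j}\,\rho_1=-\int\phi_jv_j\cdot G_j\,\rho_0+\int\zeta\phi_j\frac{\rho_1-\rho_0}{\delta_j}.
\end{equation}
By \eqref{eq:product}, the right hand side tends to $-\int\phi\,v\cdot\nabla\zeta=\int\zeta\,v\cdot\nabla\phi$.

By \eqref{eq:pot}, the first term on the left of \eqref{eq:energy} is $\int\zeta H_j(v_j)+o(1)$. By convexity, its lower limit is at least $\int\zeta H(v)$. For the second term, let $w$ be a smooth field. Then \eqref{eq:dual} gives, on $\spt\zeta$,
\[
\frac{\phi_j(x)-\psi_j(x)}{\delta_j}\ge\frac{\phi_j(x)-\phi_j(x-\delta_jw(x))}{\delta_j}-H_j(w(x))-o(1).
\]
The difference quotient on the right converges weakly in $L^2$ to $\nabla\phi\cdot w$. Taking the supremum over $w$, the lower limit of the second term is at least $\int\zeta H^*(\nabla\phi)$, where $H^*$ is the Legendre transform of $H$.

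Since $H(v)+H^*(\nabla\phi)\ge v\cdot\nabla\phi$, equality must hold throughout. Thus $\nabla\phi=\nabla H(v)$ and $\int\zeta H_j(v_j)\to\int\zeta H(v)$. In particular $v$ is continuous in $B_{2/3}$, and
\[
\int\zeta\,\big(H_j(v_j)-H_j(v)-\nabla H_j(v)\cdot(v_j-v)\big)\to0.
\]
Strict convexity of $H$ gives convergence in measure. The convergence of $H_j(v_j)$ in $L^1(B_{1/2})$ then follows from Scheff\'e's lemma.
\end{proof}

\subsection{The three ranges of scales}

If $a=b/(|b|+\delta)$, the cost $h(b+y-x)$ is identified with $\delta^2H_a((y-x)/\delta)$. We say that a problem has property $\mathcal P(b,\delta,\eta)$ if it has this cost and is $(H_a,\delta,\eta)$-flat. The \emph{$(\vartheta,d)$-rescaling} is the change of variables
\[
x=\vartheta x',\qquad y=d+\vartheta y',
\]
with the values of the densities unchanged. It replaces $b$ by $b'=(b+d)/\vartheta$.

We say that a problem has property $\mathcal Q(\delta,\eta)$ if it satisfies (F3), satisfies (F4) with $H=H_*$, and
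\begin{equation}\label{eq:Q}
\|D_{xy}c+I\|_{C^{0,\beta}(B_2\times B_2)}+\sum_{i=0,1}\|\rho_i-1\|_{C^{0,\beta}(B_1)}\le\eta\delta.
\end{equation}
Such a problem is $(H_*,\delta,C\eta)$-flat. To see this, replace $c$ by $c(x,y)-c(x,0)-c(0,y)+\frac12|x|^2+\frac12|y|^2$.

\begin{lemma}\label{lem:step}
Let $n,p,\beta$ be as in Theorem \ref{thm:eps}. There are $\vartheta_0,\dots,\vartheta_3\in(0,\frac1{16}]$, $\eta_1,\eta_2,\eta_3\in(0,1)$ and $K,C\ge1$, depending only on $n,p,\beta$, with the following properties.
\begin{enumerate}
\item[(i)] Assume $\mathcal P(0,\delta,\eta)$ with $\delta,\eta\le\eta_1$. Then either the $(\vartheta_0,0)$-rescaling has $\mathcal P(0,\delta,\eta)$, or for some $|d|\le C\delta$ the $(\vartheta_1,d)$-rescaling has $\mathcal P(b',K\delta,\eta)$ with $K\delta\le\eta_2|b'|$.
\item[(ii)] Assume $\mathcal P(b,\delta,\eta)$ with $\delta,\ \eta,\ \delta/|b|\le\eta_2$. Then for some $|d|\le\frac12\min\{|b|,1\}$ the $(\vartheta_2,d)$-rescaling has $\mathcal P(b',\vartheta_2^{-1/2}\delta,\eta)$.
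\item[(iii)] Assume $\mathcal Q(\delta,\eta)$ with $\delta,\eta\le\eta_3$. Then $\mathcal Q(\vartheta_3^{\beta/2}\delta,\eta)$ holds after a change of variables $x=\vartheta_3Ux'$, $y=d+\vartheta_3Vy'$, with $|U-I|+|V-I|+|d|\le C\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each case we fix the radii as specified below, and suppose that the statement fails along a sequence for which the small parameters tend to zero. We apply Lemma \ref{lem:lin} and show that the conclusion holds for large $j$. Condition (F3) at the new scale always follows from part (a) of that lemma. In (i) and (ii), condition (F2) is inherited because $\delta$ does not decrease, so only (F4) has to be checked.

(ii) Take $d=\delta_jv(0)$. The new normalized displacement is $\vartheta_2^{-1/2}(v_j-v(0))$, and the new parameter $t$ is comparable to $\vartheta_2^{1/2}t_j$. By \eqref{eq:H}, the new average in (F4) is at most
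\[
\frac C{\vartheta_2}\fint_{B_{\vartheta_2}}\big(1+t_j|v_j-v(0)|\big)^{p-2}|v_j-v(0)|^2.
\]
The integrand is bounded by $C(1+H_j(v_j))$. So this expression converges to $C\vartheta_2^{-1}\fint_{B_{\vartheta_2}}|v-v(0)|^2\le C\vartheta_2$, which is less than $1$ for small $\vartheta_2$.

(i) Now $|v|=|\nabla\phi|^{q-1}$ with $\phi$ $q$-harmonic, and \eqref{eq:main} gives
\[
|v(x)|\le C_1\big(|v(0)|+|x|^{\sigma(q-1)}\big)\quad\text{in }B_{1/4}.
\]
Since $\sigma(q-1)>1$, we can fix $\vartheta_0$ with $C_1\vartheta_0^{\sigma(q-1)}\le\vartheta_0/2$. Let $c_0=\vartheta_0/(2C_1)$. If $|v(0)|\le c_0$, then $|v|\le\vartheta_0$ in $B_{\vartheta_0}$. Hence $\lim\fint_{B_{\vartheta_0}}h(v_j/\vartheta_0)\le1/p<1$, and the first alternative holds.

If $|v(0)|>c_0$, take $d=\delta_jv(0)$ and $K=\eta_2c_0/\vartheta_1$, so that $K\delta_j\le\eta_2|b'|$. The new parameter $a'$ does not depend on $j$, and $|a'|\ge1/2$. The new average in (F4) converges to
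\[
\fint_{B_{\vartheta_1}}H_{a'}\Big(\frac{v-v(0)}{\eta_2c_0}\Big)\le\frac C{(\eta_2c_0)^2}\,\sup_{B_{\vartheta_1}}|v-v(0)|^2.
\]
By \eqref{eq:classical} this is less than $1$ if $\vartheta_1$ is small, depending only on $n$ and $p$. We also take $\vartheta_1\le\eta_2c_0$, so that $K\ge1$.

(iii) Here $v_j\to v=\nabla\phi$ in $L^2(B_{1/2})$ with $\phi$ harmonic. So $E=Dv(0)$ is symmetric and trace free. Take
\[
d=\delta_jv(0),\qquad U=I-\tfrac12\delta_jE,\qquad V=\ell\,\big(-D_{xy}c(0,d)\big)^{-1}U^{-1},
\]
where $\ell>0$ is determined by $\rho_0(0)\det U=\rho_1(d)\det V$. Since $\tr E=0$, we have $\ell=1+o(\delta_j)$ and $VU^{-1}=I+\delta_jE+o(\delta_j)$.

Divide the cost by $\ell\vartheta_3^2$ and the plan by $\vartheta_3^n\rho_0(0)\det U$. In the new variables, the three functions in \eqref{eq:Q} vanish at the origin. Their H\"older seminorms are multiplied by at most $2\vartheta_3^\beta$. So the new left hand side of \eqref{eq:Q} is at most $C\vartheta_3^\beta\eta_j\delta_j\le\vartheta_3^{\beta/2}\eta_j\delta_j$ for small $\vartheta_3$. The new displacement is $\vartheta_3^{-1}V^{-1}(T_jx-d-VU^{-1}x)$. Hence the new average in (F4) converges to
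\[
\tfrac12\,\vartheta_3^{-2-\beta}\fint_{B_{\vartheta_3}}|v-v(0)-Ex|^2\le C\vartheta_3^{2-\beta},
\]
which is less than $1$ for small $\vartheta_3$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:eps}}

We choose, in this order, $\delta_*\le\eta_3$ small, $M$ large, $\delta_0$ small and $\e$ small. Fix $x_0\in B_1$ and translate it to the origin in both variables. By \eqref{eq:small} and Lemma \ref{lem:Linf}, the problem has $\mathcal P(0,\delta_0,\delta_0)$.

Apply Lemma \ref{lem:step}(i) as long as its first alternative holds, possibly forever. If this process stops, we reach $\mathcal P(b,\delta,\delta_0)$ with $\delta=K\delta_0\le\eta_2|b|$ and $|b|<M$.

We then apply (ii) until $|b|\ge M$. At each step $2|b|\le|b'|\le2|b|/\vartheta_2$. Since $\vartheta_2\le1/16$, neither $\delta/|b|$ nor $\delta^{3/2}/|b|$ increases. Therefore, up to and including the last step,
\[
\delta\le(2M/\vartheta_2)^{2/3}(K\delta_0)^{1/3}.
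\]
For small $\delta_0$ this is less than $\min\{\eta_2,\delta_*\}$, so all these steps are allowed.

Once $|b|\ge M$, consider $\Gamma=|b|^{2-p}D^2h(b)$, whose eigenvalues lie in $[p-1,1]$. Substitute $x=\frac12\sqrt{p-1}\,\Gamma^{-1/2}x'$, and likewise for $y$. After multiplying the cost by a constant, $D_{xy}c(0,0)=-I$, and the left hand side of \eqref{eq:Q} is at most $C/M+\e$. The new unit ball lies in the previous $B_{1/2}$. So by Lemma \ref{lem:lin}(a), $|y'-x'|\le\min\{\delta_*,1/2\}$ for all pairs of $S$ with an entry in that ball, provided $\delta_0$ is small. Thus $\mathcal Q(\delta_*,\eta_3)$ holds if $M$ is large and $\delta_0,\e$ are small.

From here on we apply (iii) indefinitely. The parameters $\delta$ decay geometrically, so the products of the matrices $U$, and those of the matrices $V$, stay within $C\delta_*$ of $I$.

At every step of the whole procedure, the original variables are $x=x_0+r\bar Ux'$ and $y=y_0+r\bar Vy'$. Here $\bar U$ and $\bar U^{-1}$ are bounded, $|\bar V-\bar U|\le C\delta_*$, and the current map $T'$ satisfies $\fint_{B_1}|T'x'-x'|\le C\delta_*$. Moreover,
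\[
Tx-x-(y_0-x_0)=r\bar V(T'x'-x')+r(\bar V-\bar U)x'.
\]
The radii $r$ tend to zero, and the ratio of consecutive radii is bounded below in terms of $n,p,\beta$. Consequently
\[
\inf_{b\in\R^n}\fint_{B_r(x_0)}|Tx-x-b|\,dx\le C(n,p,\beta)\,\delta_*\,r\qquad\text{for all }x_0\in B_1,\ 0<r\le1.
\]
So the mollifications of $T-I$ have gradients bounded by $C\delta_*$ in $B_1$. It remains to choose $\delta_*$ with $C\delta_*\le L$. \qed

\section{Partial regularity}\label{sec:partial}

\begin{theorem}\label{thm:partial}
Let $n=3$ and $4/3\le p<2$, or more generally let $n,p$ be as in Theorem \ref{thm:eps}. Let $\rho_0,\rho_1\in C^{0,\beta}(\R^n)$, $0<\beta<1$, be compactly supported probability densities, and let $T$ be the optimal map for the cost $|x-y|^p$. Then there are open sets $\Omega_i\subset\{\rho_i>0\}$, with $|\{\rho_i>0\}\setminus\Omega_i|=0$, such that $T$ is a locally bi-Lipschitz homeomorphism from $\Omega_0$ onto $\Omega_1$.
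\end{theorem}

\begin{proof}
By \cite[Theorem 1]{GK}, $T$ is of class $C^{1,\beta}$ on an open set containing almost every point where $Tx\neq x$. It remains to consider $F=\{x:\rho_0(x)>0,\ Tx=x\}$. We have $(x,x)\in S$ for a.e. $x\in F$.

Let $x_0\in F$ be a point of density one of $F$. As $R\to0$, every point of $B_{2R}(x_0)$ is within $o(R)$ of some $x'$ with $(x',x')\in S$. By Lemma \ref{lem:Linf}, $|y-x|=o(R)$ uniformly over the pairs of $S$ with an entry in $B_R(x_0)$. Hence
\[
\int_{B_R(x_0)}\rho_0\le\int_{B_{R+o(R)}(x_0)}\rho_1,
\]
and the same holds with the densities exchanged. So $\rho_1(x_0)=\rho_0(x_0)>0$. Rescale $B_R(x_0)$ to $B_4$ and divide both densities by $\rho_0(x_0)$. For small $R$ condition \eqref{eq:small} holds, and therefore $T$ is Lipschitz near $x_0$.

Thus $T$ has a locally Lipschitz representative on an open set $U_0$ of full measure in $\{\rho_0>0\}$. By symmetry, so does $T^*$ on an open set $U_1$ of full measure in $\{\rho_1>0\}$. The sets $\Omega_0=U_0\cap T^{-1}(U_1)$ and $\Omega_1=U_1\cap(T^*)^{-1}(U_0)$ are open and of full measure. The identities $T^*\circ T=I$ on $\Omega_0$ and $T\circ T^*=I$ on $\Omega_1$ hold almost everywhere, and so everywhere by continuity.
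\end{proof}

\begin{remark}\label{rmk:other}\rm
By \cite[Theorem 2.2]{MWZ2}, estimate \eqref{eq:main} holds in $\R^n$ with some $\sigma>1/(q-1)$ if and only if the $C^{p'}$-regularity conjecture holds for $(n,q)$. In view of the preprints \cite{LL,MWZ1}, Theorems \ref{thm:eps} and \ref{thm:partial} therefore also hold in every dimension when $p\in(1,2)$ is sufficiently close to $2$ or to $1$.
\end{remark}

\section{Appendix}

We use the notation in \eqref{eq:param} and \eqref{eq:ABX}.

\begin{lemma}\label{lem:det}
If $1<k\le3$ and $0<\gamma\le1$, then $B+2c_2>0$, and $\Delta(\Lambda)>0$ for $\Lambda=2$, for $\Lambda=6$ and for $\Lambda\ge12$.
\end{lemma}

\begin{proof}
Write $\kappa=k-1$ and $\bar\theta=(k+1)/2k\in[2/3,1)$, so that $\theta=\gamma\bar\theta$. We have
\[
c_1\ge\tfrac{15}2,\qquad4\le c_2\le\tfrac43c_1,\qquad\mu\le\frac{13}\kappa,\qquad\mu\lambda\le\frac{(3k+4)\kappa}{4k}\,c_2\le\tfrac{13}6c_2.
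\]
The last inequality gives $B+2c_2>0$.

Expanding \eqref{eq:ABX}, we find $\Delta=\Delta_0+\mu\Delta_1-\mu^2\lambda(2+\gamma)$, where
\begin{align*}
\Delta_0(\Lambda)&=c_1c_2\big(\Lambda-(\theta+1)(\theta+2)\big)^2+sc_1\big((\theta+2)^2-2\Lambda(\theta+1)\big)\\
&\qquad+sc_2\big(2(\theta+1)^2-\Lambda s\big)+s^2(2-\Lambda),\\
\Delta_1(\Lambda)&=c_1\big(\Lambda(2+\gamma)-\lambda(\theta+2)^2\big)+c_2\big((2+\gamma)(\theta+1)^2-\lambda\Lambda\big)+s\gamma\,\frac{k-2}k.
\end{align*}

\emph{The case $\Lambda=2$.} These formulas reduce to
\begin{align}
\Delta_0(2)&=\theta^2\big(c_1c_2(\theta+3)^2+s(c_1+2c_2)\big),\notag\\
\kappa^2\Delta_1(2)&=-4\gamma(3+2\theta)+\theta^2(8+4k-2k^2+2k\gamma)+\kappa^2s\gamma\,\frac{k-2}k.\label{eq:D1}
\end{align}
Substituting \eqref{eq:param} gives $2k^3\kappa^4\gamma^{-2}\Delta(2)=e_0+e_1\gamma+e_2\gamma^2$, with
\begin{align*}
e_0&=-29k^7-4k^6+216k^5+350k^4+233k^3+94k^2+4k,\\
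e_1&=-14k^7-46k^6+95k^5+315k^4+177k^3+11k^2+34k+4,\\
e_2&=-14k^6+2k^5+67k^4+39k^3-11k^2+11k+2.
\end{align*}
For fixed $\gamma\in(0,1]$, the coefficient of $k^7$ in $e_0+e_1\gamma+e_2\gamma^2$ is negative, and those of $k^5,\dots,k^0$ are positive. So the quotient of this polynomial by $k^6$ decreases in $k$, and it is enough to check the sign at $k=3$. There the polynomial equals
\[
21648-10568\gamma-3304\gamma^2\ge7776.
\]

\emph{The case $\Lambda=6$, $\gamma=1$.} Here $\lambda(2+\gamma)=3(k+1)/k$, and
\[
\Delta_0(6)=-\frac{3(42k^5+90k^4+35k^3-18k^2-7k-2)}{2k^3\kappa^2},\qquad\Delta_1(6)=\frac{3(17k^2+34k+9)}{2k\kappa}.
\]
Hence
\begin{equation}\label{eq:six}
\tfrac23\,k^3\kappa^2\Delta(6)=k^3(48+14k-9k^2)+22k^2+7k+2,
\end{equation}
which is positive because $48+14k-9k^2\ge9$ on $[1,3]$.

\emph{The case $\Lambda=6$, $\gamma<1$.} Write $\Delta(6)=F(\theta)-G(\theta)+\mu R(\gamma)$, where
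\begin{align*}
F(\theta)&=c_1c_2(4-3\theta-\theta^2)^2,\\
G(\theta)&=c_1(8+24\theta+15\theta^2-2\theta^3)+c_2(4+16\theta+14\theta^2-4\theta^3)+4(1+2\theta)^2,\\
R(\gamma)&=\Delta_1(2)+4c_1(2+\gamma)-4c_2\lambda-\mu\lambda(2+\gamma).
\end{align*}
Both $F$ and $G$ are convex on $[0,1]$. Using the tangent to $F$ at $\bar\theta$ and the identity $c_2(1-\bar\theta)=4\bar\theta/\kappa$, we get
\[
F(\theta)-\gamma F(\bar\theta)\ge(1-\gamma)\frac{c_1}\kappa\,4\bar\theta(4+\bar\theta)(4+3\bar\theta+3\bar\theta^2)\ge91(1-\gamma)\frac{c_1}\kappa.
\]
Using the chord of $G$, we get
\[
G(\theta)-\gamma G(\bar\theta)\le(1-\gamma)(8c_1+4c_2+4)\le28(1-\gamma)\frac{c_1}\kappa.
\]
From \eqref{eq:D1},
\[
\kappa^2\frac d{d\gamma}\Delta_1(2)\le-12+\bar\theta^2(16+14k-4k^2)+\tfrac{20}3\le32\bar\theta=\kappa^2\frac d{d\gamma}(4c_2\lambda).
\]
So $R'\le4c_1$, and $\mu\,(R(\gamma)-R(1))\ge-52(1-\gamma)c_1/\kappa$. Since $\mu$ is proportional to $\gamma$ and $91>28+52$, we conclude that $\Delta(6)\ge\gamma\,\big(\Delta(6)|_{\gamma=1}\big)>0$.

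\emph{The case $\Lambda\ge12$.} We have $\partial_\Lambda\Delta_1=c_1(2+\gamma)-c_2\lambda\ge0$. As $\theta<1$ and $s<3$, for $\Lambda\ge9$ we get
\[
\partial_\Lambda\Delta\ge6c_1c_2-12c_1-9c_2-9>0.
\]
Since $\Delta$ is quadratic in $\Lambda$, it follows that $\Delta(\Lambda)\ge\Delta(12)=\Delta(6)+6\,\partial_\Lambda\Delta(9)>0$.
\end{proof}

\begin{remark}\rm
At $\gamma=1$ we have $\Delta_0(6)<0$ for every $k>1$, so Lemma \ref{lem:weighted} would be false without the Pohozaev term. The restriction $q\le4$ comes from Lemma \ref{lem:det}; for instance, \eqref{eq:six} is negative at $k=7/2$.
\end{remark}

\end{document}
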